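\documentclass{article}
\usepackage{amsmath,amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\FF{{\mathcal F}}
\def\Cl{{\rm Cl}}
\def\rk{{\rm rk}_2\,}
\def\Sel{{\rm Sel}}
\def\Aut{{\rm Aut}}
\def\Disc{{\rm Disc}}
\def\Gal{{\rm Gal}}
\def\GL{{\rm GL}}
\def\cor{{\rm cor}\,}
\def\Nm{{\rm N}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\title{Cohomology classes having bounded conductor, and the $2$-class ranks
of a positive proportion of quartic extensions of any number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $F$ be a number field. By a {\it cubic} or {\it quartic extension} of $F$
we always mean a field extension of degree $n=3$ or $4$ whose normal closure has
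Galois group $S_n$, taken up to $F$-isomorphism. We order such extensions $L$ by
$$D(L):=\Nm(\Disc(L/F)).$$
In each degree, the number with $D(L)\leq X$ is asymptotic to a constant times
$X$, and a {\it positive proportion} means a subset of positive lower density.
A cubic or quartic extension has no quadratic subextension, so the $2$-ranks of
the class groups satisfy
\begin{equation}\label{trivial}
\rk\Cl(L)\geq\rk\Cl(F).
\end{equation}

For cubic extensions, equality holds a positive proportion of the time. This
follows from the determination of the average size of the $2$-torsion in their
relative class groups, due to Bhargava~\cite{B} over $\Q$ and to Bhargava,
Shankar and Wang~\cite{BSW} in general. For quadratic extensions, genus theory
makes the $2$-rank tend to infinity on a set of density one.

In this article, we determine which $2$-ranks have positive proportion in degree
four, over every base field. The only constraint is (\ref{trivial}):

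\begin{theorem}\label{main}
Let $F$ be any number field, and let $r\geq\rk\Cl(F)$ be an integer. Then a
positive proportion of the quartic extensions $L$ of $F$ satisfy $\rk\Cl(L)=r$.
\end{theorem}

\begin{corollary}\label{odd}
A number field has a positive proportion of quartic extensions of odd class
number if and only if its own class number is odd.
\end{corollary}

We prove a stronger statement that allows local conditions. Call a quartic
\'etale algebra over a completion $F_v$ {\it admissible} if one of its factors is
unramified over $F_v$. For archimedean $v$, this means that one of its factors
is $F_v$. An {\it admissible family} consists of the quartic extensions $L$ for
which $L\otimes F_v$ is a prescribed admissible algebra at each of finitely many
places $v$. For example, the totally real quartic extensions of a totally real
field form an admissible family.

\begin{theorem}\label{cong}
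Theorem~$\ref{main}$ holds in every admissible family. If $F$ has odd class
number, then for each $r\geq0$ the Sylow $2$-subgroup of $\Cl(L)$ is
$(\Z/2\Z)^r$ for a positive proportion of the fields $L$ in the family.
\end{theorem}

Inadmissible conditions can force unramified quadratic extensions through genus
theory, and Theorem~\ref{cong} does not treat them. In particular, it says
nothing about totally complex quartic extensions of $\Q$.

The same construction gives information on units. Real quadratic fields having
units of every signature have density zero. For totally real cubic fields,
Bhargava and Varma~\cite{BV} showed that the $2$-torsion in the narrow class
group has average size $2$, which is just too large to yield such units.
In degree four we have the following, which applies in particular to totally real
quartic fields over $\Q$:

\begin{theorem}\label{units}
Suppose that $F$ has odd narrow class number. Then, in every admissible family,
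a positive proportion of the fields have units of every signature.
\end{theorem}

Next, recall that Leopoldt's conjecture at $2$ for a totally real field asserts
that the field has only one $\Z_2$-extension.

\begin{theorem}\label{leopoldt}
Let $F$ be any totally real field. For a positive proportion of the totally real
quartic extensions $L$ of $F$, every $\Z_2$-extension of $L$ is the compositum of
$L$ with a $\Z_2$-extension of $F$. In particular, a positive proportion of
totally real quartic fields satisfy Leopoldt's conjecture at $2$.
\end{theorem}

Choosing suitable base fields, we conclude:

\begin{corollary}\label{degn}
Let $n$ be a multiple of $4$. Among the totally real fields of degree $n$ and
discriminant at most $X$, there are $\gg X$ that have odd class number, and
$\gg X$ that satisfy Leopoldt's conjecture at $2$.
\end{corollary}

The total number of fields of degree $n$ and discriminant at most $X$ is
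conjectured to be $O(X)$, so these bounds should have the correct order.

A quartic extension $L$ is determined by its cubic resolvent $K$ together with a
nonzero class $\xi\in H^1(F,M)$, where $M$ is a Galois module of order $4$
attached to $K$. The unramified quadratic characters of $L$ are controlled by
characters of $F$ and by a Selmer group in $H^1(F,M)$ whose local conditions
depend on $\xi$. This Selmer group always contains $\xi$. We do not compute its
average size. Instead, we show that it often contains nothing else, in three
steps:
\begin{itemize}
\item We average over $K$ the number of classes in $H^1(F,M)$ having given local
behavior. It follows that, for most $K$, each Chebotarev condition that we need
is met by a prime whose norm is bounded {\it independently of $K$}.
\item Using these primes and global duality, we construct a class $\xi$ whose
Selmer group is $\{0,\xi\}$.
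\item Since the primes are bounded, so is $D(L)/D(K)$. A positive proportion of
cubic extensions therefore yields a positive proportion of quartic extensions.
\end{itemize}
The proportions obtained are small, and we make no attempt to estimate them.

The closest earlier results are those of Ho, Shankar and Varma~\cite{HSV} in odd
degree and of Siad~\cite{S} in even degree. They produce infinitely many fields
of any degree and signature having odd class number, and Siad also obtains units
of every signature. Their fields come from binary forms or monic polynomials
ordered by height. In degree at least four, such fields are expected to have
density zero by discriminant. Heuristics for unit signatures are given by Dummit
and Voight~\cite{DV} and, in even degree, by Breen~\cite{Br}.

Several ingredients of the proof are due to others. The counting theorem that we
use is from~\cite{BSW}. The relation between quartic fields and the $2$-class
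groups of their resolvents goes back to Heilbronn~\cite{H}, and the filtration in
\S\ref{s41} was used by Klys~\cite{K} to prove reflection inequalities. The
technique of shrinking a Selmer group by ramifying at well-chosen primes is that
of Mazur and Rubin~\cite{MR2}. Alp\"oge, Bhargava and Shnidman~\cite{ABS} passed
from a positive proportion of cubic fields to a positive proportion of quartic
fields in their work on monogenicity.

Section 2 contains the averaging argument and the Chebotarev theorem with bounded
primes. In Section 3 we construct the classes $\xi$. In Section 4 we translate
their properties into statements about $L$, and prove the results above.

\section{The average number of cohomology classes having bounded conductor}

Let $G=\Gal(\bar F/F)$. For each place $v$, fix a decomposition group $G_v$ with
inertia group $I_v$, where $I_v=G_v$ if $v$ is archimedean. A character or
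cohomology class is {\it unramified} at $v$ if it vanishes on $I_v$. Throughout,
$S$ denotes a finite set of places containing those above $2$ and $\infty$.

Let $M=\F_2^2$, and identify $S_3$ with $\GL(M)$. For each cubic extension $K$,
fix a surjection $G\to\GL(M)$ under which $M\setminus\{0\}$ is the $G$-set of
embeddings of $K$. This makes $M$ a Galois module, depending on $K$. We write
$$H^1_v=H^1(G_v,M),\qquad h_v=\#M^{G_v},$$
and we let $U_v\subset H^1_v$ be the subgroup of unramified classes. Thus
$\#U_v=h_v$ for finite $v$, and $U_v=0$ for archimedean $v$. Let $R_S=R_S(K)$ be
the finite group of classes in $H^1(G,M)$ that are unramified outside $S$.

Fix a cubic \'etale $F_v$-algebra $K_v$ for each $v\in S$, and let $\FF$ be the
family of cubic extensions having these completions. For $v\in S$, the
$G_v$-module $M$ is then independent of $K\in\FF$ up to isomorphism, and its
automorphism group is $\Aut(K_v)$. We first prove:

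\begin{theorem}\label{average}
For each $v\in S$, let $Y_v\subset H^1_v$ be stable under $\Aut(K_v)$. As $K$
ranges over $\FF$, the average number of nonzero $\xi\in R_S(K)$ satisfying
$\xi_v\in Y_v$ for all $v\in S$ is
$$\prod_{v\in S}\frac{\#Y_v}{h_v}.$$
\end{theorem}

When $Y_v=U_v$ for all $v$, this is the class group average of \cite{B,BSW}, and
the general case follows from the same count.

\subsection{Quartic extensions and their cubic resolvents}

We regard $S_4=M\rtimes\GL(M)$ as the group of affine maps of $M$. A class
$\xi\in H^1(G,M)$ defines an $M$-torsor $\Omega$. This is a $G$-set with four
elements, and so it defines a quartic \'etale algebra $L_\xi$. The same
construction applies over each $F_v$.

\begin{lemma}\label{param}
The map $(K,\xi)\mapsto L_\xi$ is a bijection from pairs with $\xi\neq0$ to
quartic extensions of $F$. The class $\xi$ is unramified at $v$ if and only if
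$L_\xi\otimes F_v$ is admissible. In that case, for finite $v$, the discriminants
of $L_\xi$ and $K$ have the same valuation at $v$.
\end{lemma}

\begin{proof}
The group $H^1(G,M)$ classifies lifts of $G\to S_3$ to $S_4$ up to conjugation by
$M$. Since $M$ is irreducible, the image of a lift is either $S_4$ or a
complement to $M$. Each complement fixes a point, so the second case occurs
exactly when $\xi=0$. As $S_3$ has trivial center, the bijection follows.

Both conditions in the second assertion say that $I_v$ fixes a point of $\Omega$.
If it does, then $\Omega\cong M$ as an $I_v$-set. Hence $L_\xi$ and $F\times K$
become isomorphic over the maximal unramified extension of $F_v$.
\end{proof}

\subsection{Computation of local masses (Proof of Theorem~\ref{average})}

We use the following case of \cite[Theorem 2]{BSW}.

\begin{theorem}[Bhargava--Shankar--Wang]\label{count}
Let $n=3$ or $4$. For each place $v$, let $\Sigma_v$ be a set of isomorphism
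classes of \'etale $F_v$-algebras of degree $n$. Suppose that, for all but
finitely many $v$, it contains every algebra whose discriminant has valuation at
most $1$. Then the number of $S_n$-extensions $L/F$ of degree $n$ with
$D(L)\leq X$ and $L\otimes F_v\in\Sigma_v$ for all $v$ is
$$\frac X2\,\mathop{\rm Res}_{s=1}\zeta_F(s)\prod_v m_v+o(X),
\qquad
m_v=\Bigl(1-\frac1{\Nm v}\Bigr)\sum_{A\in\Sigma_v}\frac{|\Disc(A)|_v}{\#\Aut(A)},$$
where the factors $1-1/\Nm v$ and $|\Disc(A)|_v$ are omitted for archimedean $v$.
\end{theorem}

The quartic $F_v$-algebras with a given resolvent $K_v$ correspond to the orbits
of $\Aut(K_v)$ on $H^1_v$. Let $L_v$ correspond to the orbit $Y$. There are
$6/\#\Aut(K_v)$ homomorphisms $G_v\to S_3$ defining $K_v$. Each has
$\#Y\cdot4/h_v$ lifts to $S_4$ defining $L_v$, since there are $4/h_v$
coboundaries. In all there are $24/\#\Aut(L_v)$ homomorphisms defining $L_v$, and
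so
\begin{equation}\label{mass}
\frac1{\#\Aut(L_v)}=\frac{\#Y}{h_v}\cdot\frac1{\#\Aut(K_v)}.
\end{equation}

By additivity, we may assume in Theorem~\ref{average} that each $Y_v$ is a single
orbit, with algebra $L_v$. By Lemma~\ref{param}, we are then counting quartic
extensions $L$ that have completion $L_v$ at each $v\in S$ and are admissible
elsewhere. They satisfy $D(L)=\kappa D(K)$, where
$$\kappa=\prod_{v\in S,\ v\nmid\infty}|\Disc(K_v)|_v/|\Disc(L_v)|_v.$$
Apply Theorem~\ref{count} to these $L$ with $D(L)\leq\kappa X$, and to the
$K\in\FF$ with $D(K)\leq X$. For $v\notin S$ the two local masses agree, by
(\ref{mass}), Lemma~\ref{param}, and the equality $\#U_v=h_v$. At the places of
$S$, the ratio of the discriminant factors cancels $\kappa$. By (\ref{mass}),
what remains of the ratio of the two counts is $\prod_{v\in S}\#Y_v/h_v$. This
proves Theorem~\ref{average}.

\subsection{A Chebotarev theorem with bounded primes}

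We call a prime $q\notin S$ {\it auxiliary} for $K$ if it is unramified in $K$ and
its Frobenius acts on $M$ with order $2$. Then $h_q=2$, and we write
$U_q=\{0,e_q\}$. For a class $\eta$ unramified at $q$, define
$\lambda_q(\eta)\in\F_2$ by
$$\eta_q=\lambda_q(\eta)e_q.$$

\begin{proposition}\label{cheb}
Let $S'\supset S$ be finite, let $N/F$ be a finite abelian extension unramified
outside $S$, let $\sigma\in\Gal(N/F)$, and let $\epsilon>0$. There is a finite set
$Q$ of primes outside $S'$, all having Frobenius $\sigma$ in $N$, with the
following property. For all $K\in\FF$ outside a subset of upper density at most
$\epsilon$, every linear functional on $R_{S'}(K)$ equals $\lambda_q$ for some
$q\in Q$ that is auxiliary for $K$.
\end{proposition}

\begin{proof}
Let $Q$ be any set of $m$ primes outside $S'$ having Frobenius $\sigma$. Let
$Q(K)$ be the subset of those that are auxiliary for $K$. By Theorem~\ref{count}
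and the mass formula of \cite{Bm}, the events $q\in Q(K)$ are independent, with
densities
$$\frac{1/2}{1+(\Nm q)^{-1}+(\Nm q)^{-2}}>\frac13.$$
Chebyshev's inequality gives $\#Q(K)\geq m/4$ outside a set of density $O(1/m)$.

For $\eta\in R_{S'}$, set
$$Z(\eta)=\sum_{q\in Q(K)}(-1)^{\lambda_q(\eta)}.$$
Partition $\FF$ into finitely many families according to the completions of $K$
at $S'\cup Q$. In each of them, apply Theorem~\ref{average} with $Y_v=H^1_v$ for
$v\in S'$, with $Y_q=\{0\}$ or $\{e_q\}$ for $q\in Q(K)$, and with $Y_q=U_q$ for
the other $q\in Q$. We find that each vector in $\F_2^{Q(K)}$ is equal to
$(\lambda_q(\eta))_q$ for an average of $C\cdot2^{-\#Q(K)}$ nonzero classes
$\eta\in R_{S'}$. Here $C=\prod_{v\in S'}\#H^1_v/h_v$ is at most a constant $C_0$
depending only on $S'$.

A sum of at most $m$ independent random signs has mean absolute value at most
$\sqrt m$. Hence $\sum_{\eta\neq0}|Z(\eta)|$ has average at most $C_0\sqrt m$, and
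it is less than $m/4$ outside a set of upper density at most $4C_0/\sqrt m$.

For $K$ outside both exceptional sets and for any functional $\lambda$ on
$R_{S'}$, orthogonality gives
\begin{align*}
\#R_{S'}\cdot\#\{q\in Q(K):\lambda_q=\lambda\}
&=\sum_{\eta\in R_{S'}}(-1)^{\lambda(\eta)}Z(\eta)\\
&\geq\#Q(K)-\sum_{\eta\neq0}|Z(\eta)|>0.
\end{align*}
The proposition follows on taking $m$ large.
\end{proof}

\section{The construction of classes having minimal Selmer group}

Fix a quartic \'etale algebra $L_v$ for each $v\in S$, not necessarily admissible.
Let $\FF$ be the family of cubic extensions whose completions at $S$ are the
resolvents of the $L_v$. For each $K\in\FF$, choose classes $y_v\in H^1_v$
defining $L_v$, and choose subgroups $W_v\subset H^1_v$ such that
\begin{equation}\label{cond}
y_v\in W_v\ \ (v\in S),\qquad \prod_{v\in S}\frac{\#W_v}{h_v}\leq1.
\end{equation}
We define
$$\Sel_W(K)=\{\eta\in R_S:\eta_v\in W_v\text{ for all }v\in S\}.$$
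If $\xi\in H^1(G,M)$, and $T$ is the set of primes outside $S$ at which $\xi$
ramifies, we also define
$$\Sel_W(\xi)=\{\eta\in R_{S\cup T}:\eta_v\in W_v\text{ for }v\in S,\ \
\eta_q\in\{0,\xi_q\}\text{ for }q\in T\}.$$
In this section we prove:

\begin{theorem}\label{construct}
Let $N/F$ be a finite abelian extension unramified outside $S$, and let
$\sigma_1,\ldots,\sigma_k\in\Gal(N/F)$. Suppose that $\dim\Sel_W(K)<k$ for a
subset of $\FF$ of lower density at least $1/2$. Then a positive proportion of the
quartic extensions of $F$ are of the form $L_\xi$, where $K\in\FF$ and
\begin{itemize}
\item[{\rm (a)}] $\xi_v=y_v$ for all $v\in S$;
\item[{\rm (b)}] outside $S$, the class $\xi$ ramifies exactly at a set
$T=\{q_1,\ldots,q_k\}$ of $k$ auxiliary primes, and $q_i$ has Frobenius
$\sigma_i$ in $N$;
\item[{\rm (c)}] $\Sel_W(\xi)=\{0,\xi\}$.
\end{itemize}
\end{theorem}

\subsection{Global duality}

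The nonzero alternating form on $M$ identifies $M$ with its Cartier dual. Local
duality then gives a perfect pairing $\langle\ ,\ \rangle_v$ on $H^1_v$, with
values in $\F_2$. We recall the following facts; see \cite[\S2.3]{DDT}. For finite
$v$ we have
\begin{equation}\label{euler}
\#H^1_v=h_v^2\,|4|_v^{-1}.
\end{equation}
For $v\nmid2\infty$, the subgroup $U_v$ is its own annihilator. The local pairings
of two global classes sum to zero. Finally, if $W^\perp$ denotes the collection of
annihilators of the $W_v$, then the Greenberg--Wiles formula reads
\begin{equation}\label{GW}
\frac{\#\Sel_W(K)}{\#\Sel_{W^\perp}(K)}=\prod_{v\in S}\frac{\#W_v}{h_v}.
\end{equation}

For an auxiliary prime $q$, the group $H^1_q/U_q$ has order $2$. We write
$a_q(\zeta)\in\F_2$ for the image in it of a class $\zeta$, so that $a_q(\zeta)=1$
exactly when $\zeta$ ramifies at $q$. If $\eta$ is unramified at $q$, then
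\begin{equation}\label{pair}
\langle\zeta_q,\eta_q\rangle_q=a_q(\zeta)\lambda_q(\eta).
\end{equation}

\begin{lemma}\label{PT}
Let $S'\supset S$ be finite, let $z_v\in H^1_v$ for $v\in S'$, and let $T$ be a
finite set of auxiliary primes outside $S'$. Suppose that
$$\sum_{q\in T}\lambda_q(\eta)=\sum_{v\in S'}\langle z_v,\eta_v\rangle_v
\quad\text{for all }\eta\in R_{S'}.$$
Then some $\zeta\in R_{S'\cup T}$ ramifies at every prime of $T$ and satisfies
$\zeta_v=z_v$ for all $v\in S'$.
\end{lemma}

\begin{proof}
By Poitou--Tate duality \cite[Theorem 2.3.4]{MR1}, the image of $R_{S'\cup T}$ in
$$\bigoplus_{v\in S'}H^1_v\ \oplus\ \bigoplus_{q\in T}H^1_q/U_q$$
is the annihilator of the image of $R_{S'}$. By (\ref{pair}), the hypothesis says
that the element $((z_v),(1,\ldots,1))$ lies in this annihilator.
\end{proof}

\subsection{Choosing the ramified primes (Proof of Theorem~\ref{construct})}

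For $i=1,\ldots,k$ in turn, let $Q_i$ be the set given by Proposition~\ref{cheb}
with $S'=S\cup Q_1\cup\cdots\cup Q_{i-1}$, $\sigma=\sigma_i$, and
$\epsilon=1/(4k)$. Discard the exceptional fields, and also those with
$\dim\Sel_W(K)\geq k$. A subset of $\FF$ of lower density at least $1/4$ remains.

Fix $K$ in this subset. Linear functionals extend from subspaces. So once
$q_1,\ldots,q_{i-1}$ have been chosen from $Q_1,\ldots,Q_{i-1}$, we may choose an
auxiliary prime $q_i\in Q_i$ for which $\lambda_{q_i}$ is any given functional on
$R_{S\cup\{q_1,\ldots,q_{i-1}\}}$. Let $d=\dim\Sel_W(K)$. We first construct a
class satisfying (a) and (c) with $d+1$ ramified primes, and then add the
remaining primes one at a time.

\medskip\noindent{\bf The first $d+1$ primes.}
Put $A=\Sel_W(K)$. By (\ref{cond}) and (\ref{GW}), the group $\Sel_{W^\perp}(K)$
contains a subspace $B$ of dimension $d$. There is a linear map
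$$(\mu_1,\ldots,\mu_d):R_S\to\F_2^d$$
that is bijective on both $A$ and $B$. Indeed, choose complements $A'$ and $B'$ of
$A\cap B$ in $A$ and $B$, so that $A+B=A\oplus B'$. Take any isomorphism
$A\to\F_2^d$, send $B'$ isomorphically to the image of $A'$, and extend to $R_S$.

Define one more functional by
$$\mu_{d+1}(\eta)=\mu_1(\eta)+\cdots+\mu_d(\eta)
+\sum_{v\in S}\langle y_v,\eta_v\rangle_v.$$
Choose $T=\{q_1,\ldots,q_{d+1}\}$ so that $\lambda_{q_i}=\mu_i$ on $R_S$.
Lemma~\ref{PT} provides a class $\xi\in R_{S\cup T}$ that satisfies (a) and
ramifies at every prime of $T$. It lies in $\Sel_W(\xi)$, since $y_v\in W_v$.

Let $\eta\in\Sel_W(\xi)$, and put $a_i=a_{q_i}(\eta)$. Pairing $\eta$ with the
elements of $B$ shows that $\sum_i a_i\mu_i$ vanishes on $B$. Since $y_v\in W_v$,
we have $\mu_{d+1}=\mu_1+\cdots+\mu_d$ on $B$. As $\mu_1,\ldots,\mu_d$ are
independent on $B$, all the $a_i$ have a common value $a$. Thus $\eta+a\xi$ lies
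in $A$. At each $q\in T$ it is unramified and belongs to $\{0,\xi_q\}$, so it
vanishes there. It is therefore killed by $\mu_1,\ldots,\mu_d$, and so
$\eta=a\xi$. This proves (c).

\medskip\noindent{\bf Adding a prime.}
Suppose that $\xi$ satisfies (a) and (c) and ramifies, outside $S$, exactly at
$T=\{q_1,\ldots,q_j\}$, where $1\leq j<k$. Choose $q=q_{j+1}$ so that
$\lambda_q=a_{q_1}$ on $R_{S\cup T}$. By (\ref{pair}) and Lemma~\ref{PT}, there is
a class $\zeta\in R_{S\cup T\cup\{q\}}$ that ramifies at $q$, equals $e_{q_1}$ at
$q_1$, and vanishes at the other places of $S\cup T$.

Set $\xi'=\xi+\zeta$. This class satisfies (a) and ramifies at every prime of
$T\cup\{q\}$, and we have
$$\xi'_{q_1}=\xi_{q_1}+e_{q_1},\qquad \xi'_q=e_q+\zeta_q.$$
Let $\eta'\in\Sel_W(\xi')$. Write $\eta'=\eta+a\zeta$ with $\eta\in R_{S\cup T}$,
and put $b=a_{q_1}(\eta)$. Then $\eta'_q=be_q+a\zeta_q$, so the condition at $q$
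gives $a=b$. The condition at $q_1$ reads
$$\eta_{q_1}+ae_{q_1}=b(\xi_{q_1}+e_{q_1}),$$
whence $\eta_{q_1}=b\xi_{q_1}$. Since $\zeta$ vanishes at the other places of
$S\cup T$, it follows that $\eta\in\Sel_W(\xi)$. Hence $\eta=b\xi$ and
$\eta'=b\xi'$, so $\xi'$ satisfies (c).

\medskip
Repeating this step gives a nonzero class $\xi$ satisfying (a), (b) and (c). By
Lemma~\ref{param}, the discriminants of $L_\xi$ and $K$ agree outside the fixed
finite set $S\cup Q_1\cup\cdots\cup Q_k$. Thus $D(L_\xi)\leq cD(K)$ for a constant
$c$ independent of $K$. There are $\gg X$ fields $K$ in our subset with
$D(K)\leq X/c$, and they give distinct quartic extensions with $D(L_\xi)\leq X$.
This proves Theorem~\ref{construct}.

\section{A positive proportion of quartic extensions have each $2$-class rank}

We now apply Theorem~\ref{construct} with three choices of the groups $W_v$. In
each case, condition (c) will show that the relevant quadratic characters of
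$L_\xi$ come from $F$. We write characters additively, and we regard them both as
Galois characters and as id\`ele class characters. On id\`eles, restriction from
$F$ to $L$ is composition with the norm, and the corestriction $\cor\chi$ is
obtained by evaluating $\chi$ on the id\`eles of $F$.

\subsection{Quadratic characters of a quartic extension}\label{s41}

Let $L=L_\xi$ with $\xi\neq0$, and let $\Omega$ be its torsor. Let $P$ be the
module of functions $\Omega\to\F_2$, and let $P_0$ be the submodule of functions
whose values sum to zero. These are the affine functions. Taking linear parts and
using the self-duality of $M$ identifies $P_0/\F_2$ with $M$. We obtain an exact
sequence
\begin{equation}\label{seq}
0\to M\to P/\F_2\to\F_2\to0.
\end{equation}
Sending a point to its indicator function identifies the $M$-torsor $\Omega$ with
the preimage of $1$. Hence the connecting map of (\ref{seq}) sends $1$ to $\xi$.

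By Shapiro's lemma, $H^1(G,P)$ is the group of characters of $L$ with values in
$\F_2$. The inclusion $\F_2\to P$ induces restriction, and the sum map $P\to\F_2$
induces corestriction. A character is unramified at all places above $v$ exactly
when its class vanishes on $I_v$.

Write $c(\chi)$ for the image of a character $\chi$ in $H^1(G,P/\F_2)$. The long
exact sequences give the following.

\begin{lemma}\label{descent}
Let $\chi\in H^1(G,P)$, and let $H$ be a closed subgroup of $G$.
\begin{itemize}
\item[{\rm (a)}] If $\cor\chi=0$, then $\chi$ comes from $H^1(G,P_0)$. The image
$\eta\in H^1(G,M)$ of any such preimage maps to $c(\chi)$.
\item[{\rm (b)}] If $c(\chi)|_H=0$, then $(\cor\chi)|_H=0$, and any $\eta$ as in
{\rm (a)} satisfies $\eta|_H\in\{0,\xi|_H\}$.
\item[{\rm (c)}] If some $\eta$ as in {\rm (a)} lies in $\{0,\xi\}$, then
$c(\chi)=0$, and $\chi$ is the restriction of a character $\varphi:G\to\F_2$.
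\end{itemize}
\end{lemma}

In particular, taking $H=I_v$, we see that if $\chi$ is unramified above $v$, then
$\cor\chi$ is unramified at $v$. If $\xi$ is also unramified at $v$, then so is
$\eta$. At the primes where $\xi$ ramifies, we use the next two lemmas.

\begin{lemma}\label{local}
Suppose that $\chi$ is unramified above a finite place $v$. Suppose also that
either $L\otimes F_v$ is a totally ramified field, or $v$ is an auxiliary prime at
which $\xi$ ramifies. Then $c(\chi)|_{G_v}=0$.
\end{lemma}

\begin{proof}
On $G_v$, the class $\chi$ is represented by a cocycle on $G_v/I_v$ with values in
$P^{I_v}$. In the first case $P^{I_v}$ consists of the constants, and we are done.

In the second case, $I_v$ acts on $\Omega$ through a nontrivial group of
translations. This group is cyclic because $v$ is odd, and it is normalized by
Frobenius. It is therefore $\{0,m\}$, where $m$ is the nonzero vector fixed by
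Frobenius. The image of $P^{I_v}$ in $P/\F_2$ is $\{0,m\}\subset M$. Since
$\{0,m\}=({\rm Frob}_v-1)M$, an unramified cocycle with values in this subgroup is
a coboundary in $M$.
\end{proof}

\begin{lemma}\label{torsion}
Let $q$ be an auxiliary prime at which $\xi$ ramifies, and let
$x_q\in L\otimes F_q$ be a uniformizer in each factor. Then $x_q^2$ is a unit
times a uniformizer of $F_q$. For any character $\varphi:F_q^\times\to\F_2$, the
character $\varphi\circ\Nm$ is unramified, and $\varphi(\Nm x_q)\neq0$ if and only
if $\varphi$ is ramified.
\end{lemma}

\begin{proof}
By the preceding proof, every place above $q$ has ramification index $2$. This
gives the assertion on $x_q^2$. Since $q$ is odd, it also shows that
$\varphi\circ\Nm$ is unramified. The norm of $x_q$ has valuation $2$, so
$\varphi(\Nm x_q)=0$ when $\varphi$ is unramified.

Now let $\varphi$ be ramified. The decomposition group in $S_4$ is a $2$-group
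containing an odd permutation, and its quotient by $\{0,m\}$ is cyclic. It is
therefore either generated by two disjoint transpositions, or cyclic of order
$4$. In the first case, $L\otimes F_q$ is the product of the two ramified quadratic
extensions of $F_q$, and $\varphi$ becomes trivial over exactly one of them. In the
second case, $L\otimes F_q$ is a field whose only quadratic subfield is unramified,
so $\varphi$ does not become trivial over it. In both cases, $\varphi\circ\Nm$ is
the nontrivial unramified character on exactly one factor, and hence
$\varphi(\Nm x_q)\neq0$.
\end{proof}

\subsection{Class groups (Proofs of Theorems~\ref{main} and \ref{cong})}

Let $V$ be the group of classes in $F^\times/F^{\times2}$ having even valuation at
every prime. Put $\rho=\rk\Cl(F)$ and $t=\dim V$. Then $t$ is the sum of $\rho$ and
the number of archimedean places, so $t\geq1$. The field $N=F(\sqrt V)$ is
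unramified outside $2$ and $\infty$, and it contains every unramified quadratic
extension of $F$.

For a finite set $T$ of odd primes, let $X_T$ be the group of characters
$G\to\F_2$ unramified at all places outside $T$, including the archimedean ones.
It is dual to $\Cl_T/2$, where $\Cl_T$ is the ray class group of conductor
$\prod_{q\in T}q$. The exact sequence
$$V\to\bigoplus_{q\in T}{\mathcal O}_q^\times/{\mathcal O}_q^{\times2}
\to\Cl_T/2\to\Cl(F)/2\to0$$
shows that
\begin{equation}\label{genus}
\dim X_T=\rho+\#T-\dim\langle{\rm Frob}_q:q\in T\rangle,
\end{equation}
where the span is taken in $\Gal(N/F)\cong\F_2^t$.

Consider an admissible family. Enlarge its set of places to a set $S$ containing
those above $2$ and $\infty$, by prescribing $L_v=F_v^4$ at the new places. By
Lemma~\ref{param} we have $y_v\in U_v$, so the groups $W_v=U_v$ satisfy
(\ref{cond}). By Theorem~\ref{average}, the average number of nonzero elements in
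$\Sel_W(K)$ is
$$\prod_{v\mid\infty}h_v^{-1}\leq\frac12.$$
Hence $\Sel_W(K)=0$ on a set of lower density at least $1/2$.

Apply Theorem~\ref{construct} with $k=t+r-\rho$, taking $\sigma_1,\ldots,\sigma_t$
to be a basis of $\Gal(N/F)$ and the other $\sigma_i$ to be trivial. Let $L=L_\xi$
be one of the resulting fields. It belongs to our family, and $\dim X_T=r$ by
(\ref{genus}). We claim that restriction gives an isomorphism
\begin{equation}\label{iso}
X_T\cong{\rm Hom}(\Cl(L),\F_2).
\end{equation}

The map is defined by Lemma~\ref{torsion}, and it is injective because $L/F$ has
no quadratic subextension. For surjectivity, let $\chi$ be a character of $\Cl(L)$
with values in $\F_2$. Then $\cor\chi$ is everywhere unramified, so it factors
through $\Gal(N/F)$. By Lemmas~\ref{descent}(b) and \ref{local}, it vanishes at
every prime of $T$. The Frobenius elements of these primes generate $\Gal(N/F)$,
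so $\cor\chi=0$.

Let $\eta$ be as in Lemma~\ref{descent}(a). The same two lemmas show that $\eta$ is
unramified outside $T$ and that $\eta_q\in\{0,\xi_q\}$ for $q\in T$. Thus
$\eta\in\Sel_W(\xi)=\{0,\xi\}$, and $\chi$ is the restriction of a character
$\varphi:G\to\F_2$. Above each $v\notin T$ there is a place of $L$ unramified over
$v$, so $\varphi$ is unramified at $v$. Therefore $\varphi\in X_T$. This proves
(\ref{iso}), and hence $\rk\Cl(L)=r$.

Finally, suppose that the class number $h$ of $F$ is odd. For $q\in T$, let
${\mathfrak a}_q$ be the product of the primes of $L$ above $q$. Since
${\mathfrak a}_q^2=q{\mathcal O}_L$, the class of ${\mathfrak a}_q^h$ has order at
most $2$. Every nonzero element of $X_T$ ramifies at some $q\in T$. By (\ref{iso})
and Lemma~\ref{torsion}, no nonzero character $\Cl(L)\to\F_2$ kills all the
${\mathfrak a}_q^h$. These classes therefore generate the Sylow $2$-subgroup of
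$\Cl(L)$, which is thus $(\Z/2\Z)^r$.

This proves Theorems~\ref{main} and \ref{cong}. Corollary~\ref{odd} follows from
Theorem~\ref{main} and (\ref{trivial}).

\subsection{Units of every signature (Proof of Theorem~\ref{units})}

Suppose that the narrow class number $h^+$ of $F$ is odd, and keep $S$ and $N$ as
above. Take $W_v=U_v$ for finite $v\in S$, and $W_v=H^1_v$ for archimedean $v$. The
latter group has order $4=h_v$ if $v$ is real and $G_v$ acts trivially on $M$, and
it is zero otherwise. So (\ref{cond}) holds.

By Theorem~\ref{average}, the average size of $R_S(K)$ is finite. We may therefore
choose $k$ so that $\dim R_S(K)<k$ on a set of lower density at least $1/2$. Apply
Theorem~\ref{construct} with this $k$ and with every $\sigma_i$ trivial. Let
$L=L_\xi$ be one of the resulting fields.

Let $\chi$ be a character of the narrow class group $\Cl^+(L)$ with values in
$\F_2$. Then $\cor\chi$ is unramified at all finite places, so it vanishes because
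$h^+$ is odd. As before, Lemmas~\ref{descent} and \ref{local} give
$\eta\in\Sel_W(\xi)$. Hence $\chi$ is the restriction of a character
$\varphi:G\to\F_2$ unramified at all finite places outside $T$.

Since $h^+$ is odd, such a character $\varphi$ is determined by the set of primes
in $T$ at which it ramifies. There are thus at most $2^k$ of them. But
$\dim X_T=k$ by (\ref{genus}), so they all lie in $X_T$. Consequently every
character $\Cl^+(L)\to\F_2$ factors through $\Cl(L)$.

The classes of the ideals ${\mathfrak a}_q^{h^+}$ have order at most $2$ in
$\Cl^+(L)$, and by Lemma~\ref{torsion} no nonzero character $\Cl^+(L)\to\F_2$ kills
all of them. So the Sylow $2$-subgroup of $\Cl^+(L)$ is elementary abelian. The
kernel of $\Cl^+(L)\to\Cl(L)$ lies in this subgroup and is killed by all its
characters, so it is trivial. This says precisely that $L$ has units of every
signature.

\subsection{Leopoldt's conjecture (Proofs of Theorem~\ref{leopoldt} and
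Corollary~\ref{degn})}

Let $F$ be totally real of degree $n_0$. We begin by choosing local conditions
that will exclude the characters coming from $F$.

\begin{lemma}\label{sigma}
There exist a finite set $\Sigma$ of primes containing those above $2$, and
uniformizers $\pi_v$ for $v\in\Sigma$, with the following property. If
$\varphi:G\to\F_2$ is unramified at all places outside $\Sigma$, and
$\varphi_v(\pi_v)=0$ for all $v\in\Sigma$, then $\varphi=0$.
\end{lemma}

\begin{proof}
For any choice of $\Sigma$ and the $\pi_v$, the characters in question form a
Selmer group $A$ for the module $\F_2$. Let $A^*$ be the dual Selmer group. The
local factors in the Greenberg--Wiles formula are $1/2$ at each real place,
$2^{[F_v:\Q_2]}$ at each $v\mid2$, and $1$ elsewhere. Hence $\#A=\#A^*$.

If $A\neq0$, choose nonzero characters $\alpha\in A$ and $\beta\in A^*$, and a prime
$p\notin\Sigma$ at which both are nontrivial. Add $p$ to $\Sigma$ with any
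uniformizer, and let $A'$ be the new group. An element of $A'$ pairs trivially with
$\beta$ at every place other than $p$, and hence also at $p$. It is therefore
unramified at $p$. As it kills $\pi_p$, it is trivial at $p$. Thus $A'\subset A$
and $\alpha\notin A'$, and the lemma follows by induction.
\end{proof}

Let $S$ consist of $\Sigma$ and the real places. At a real place, set $L_v=\R^4$
and $W_v=0$. For $v\in\Sigma$, set
$$L_v=F_v(z_v),\qquad z_v^4=-\pi_v.$$
This is a totally ramified field, and $\Nm z_v=\pi_v$. Its Galois closure has
$2$-power degree and its discriminant is not a square, so $h_v=2$. For odd
$v\in\Sigma$, set $W_v=\{0,y_v\}$.

For $v\mid2$, form the modules $P\supset P_0$ from the torsor of $y_v$, and let
$W_v$ be the image of $H^1(G_v,P_0)$ in $H^1_v$. It contains $y_v$, since the
connecting map of $0\to P_0\to P\to\F_2\to0$ sends $1$ to a preimage of $y_v$. To
find its order, consider the exact sequence
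$$H^1(G_v,P_0)\to H^1_v\to H^2(G_v,\F_2)\to H^2(G_v,P_0).$$
The last map is dual to the sum map $(P/\F_2)^{G_v}\to\F_2$. This is zero, because
$G_v$ fixes no point of the torsor. So $W_v$ has index $2$, and (\ref{euler}) gives
$\#W_v/h_v=4^{[F_v:\Q_2]}$. Altogether,
$$\prod_{v\in S}\frac{\#W_v}{h_v}=4^{-n_0}\prod_{v\mid2}4^{[F_v:\Q_2]}=1,$$
so (\ref{cond}) holds. As in the previous subsection, Theorem~\ref{construct}
applies for large $k$; here we take $N=F$. Let $L=L_\xi$ be one of the resulting
fields, all of which are totally real.

We claim that corestriction is injective on the continuous characters of $L$ with
values in $\Z_2$. If not, then after dividing by a power of $2$ we obtain a
surjective character $\theta$ with $\cor\theta=0$. Like every $\Z_2$-valued
character, $\theta$ is unramified at all places not above $2$.

Let $\chi\neq0$ be the reduction of $\theta$ modulo $2$, and let $\eta$ be as in
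Lemma~\ref{descent}(a). For $v\mid2$ we have $\eta_v\in W_v$ by the definition of
$W_v$. At all other places, Lemmas~\ref{descent}(b) and \ref{local} give the
conditions defining $\Sel_W(\xi)$. Hence $\chi$ is the restriction of a nonzero
character $\varphi:G\to\F_2$. Since $L$ has admissible completions outside
$\Sigma\cup T$, the character $\varphi$ is unramified there.

Now $\theta$ vanishes on the id\`eles of $F$ and on the local units at odd primes,
and its target is torsion-free. It therefore vanishes on $x_q$ for $q\in T$ and on
$z_v$ for $v\in\Sigma$. By Lemma~\ref{torsion}, the first statement shows that
$\varphi$ is unramified at $T$. The second shows that $\varphi_v(\pi_v)=0$ for all
$v\in\Sigma$. This contradicts Lemma~\ref{sigma}, and the claim follows.

For any $\Z_2$-valued character $\theta$ of $L$, the character
$4\theta-(\cor\theta)|_L$ has trivial corestriction, and so it is zero. Thus every
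$\Z_2$-extension of $L$ comes from $F$. Since $\Q$ has only one $\Z_2$-extension,
this proves both assertions of Theorem~\ref{leopoldt}.

Finally, let $n=4n_0$. There is a totally real field $F$ of degree $n_0$ with odd
class number: take $\Q$ or $\Q(\sqrt2)$ if $n_0\leq2$, and see \cite{HSV,S}
otherwise. There is also a real abelian field of degree $n_0$, and it satisfies
Leopoldt's conjecture by Brumer's theorem \cite{Bru}. Apply Theorem~\ref{cong} to
the first field and Theorem~\ref{leopoldt} to the second. In each case the absolute
discriminant of $L$ is a fixed multiple of $D(L)$, and a given field of degree $n$
arises from at most $n_0$ isomorphism classes of extensions of the base. This
proves Corollary~\ref{degn}.

\end{document}
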